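\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\HS}{\mathrm H^1(\S^d)}
\newcommand{\iS}[1]{\int_{\S^d}{#1}\,d\mu}
\newcommand{\ent}{\mathsf e}
\newcommand{\fis}{\mathsf i}
\newcommand{\Q}{\mathsf Q}
\newcommand{\m}{\mathsf m}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The deficit in Sobolev and interpolation inequalities\\ up to universal constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the deficit in the sharp Sobolev inequality up to a factor which is independent of the dimension, for all functions. The deficit is comparable to the least cost of splitting the function into pieces, where each piece is charged its Fisher information relative to an Aubin--Talenti function and the splitting is charged an entropy. This two-sided estimate extends to the subcritical interpolation inequalities on the sphere, uniformly up to the critical exponent. As an application, we prove that the optimal Bianchi--Egnell constant is equivalent to $4\kappa/d$ as $d\to\infty$, where $\kappa$ is the optimal dimension-free stability constant of the Gaussian logarithmic Sobolev inequality.
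\end{abstract}

\section{Introduction}\label{Sec:Intro}

Let $d\ge3$, let $d\mu$ be the normalized volume measure of $\S^d$ and write $\|u\|_p$ for the norm of $\mathrm L^p(\S^d,d\mu)$. Throughout the paper,
\[
q=2^*=\frac{2d}{d-2}\in(2,6]\qquad\text{and}\qquad A=\frac d{q-2}=\frac{d\,(d-2)}4\,.
\]
The \emph{Fisher information} and the \emph{entropies} of a real-valued function $u\in\HS$ are
\[
\fis(u)=\|\nabla u\|_2^2\,,\qquad\ent_p(u)=\frac{\|u\|_p^2-\|u\|_2^2}{p-2}\quad\text{if }p\ne2\,,\qquad\ent_2(u)=\frac12\iS{u^2\log\frac{u^2}{\|u\|_2^2}}\,.
\]
The \emph{Gagliardo--Nirenberg--Sobolev inequalities} of \cite{BakryEmery,BVV,Beckner} assert that the \emph{deficits} are nonnegative:
\begin{equation}\label{GNS}
\delta_p(u):=\fis(u)-d\,\ent_p(u)\ge0\qquad\forall\,u\in\HS\,,\quad1\le p\le q\,.
\end{equation}
For $p=2$ this is the logarithmic Sobolev inequality and for $p=q$ it is the sharp Sobolev inequality. In the latter case we drop the index:
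\[
\delta(u)=\Q(u)-A\,\|u\|_q^2\qquad\text{where}\qquad\Q(u)=\|\nabla u\|_2^2+A\,\|u\|_2^2\,.
\]
By \cite{Aubin,Talenti,Lieb}, $\delta$ vanishes exactly on the set $\mathcal M$ of the multiples of the Aubin--Talenti functions, or \emph{bubbles},
\[
B_a(z)=\Big(\frac{\sqrt{1-|a|^2}}{1-a\cdot z}\Big)^{\frac{d-2}2},\qquad a\in\R^{d+1},\quad|a|<1\,,
\]
which satisfy $\|B_a\|_q=1$ and $-\Delta B_a+A\,B_a=A\,B_a^{q-1}$.

An \emph{improved inequality} is a lower bound on the deficit. For $p<q$, the \emph{carr\'e du champ} method gives lower bounds by convex functions of $\ent_p$: see J.~Demange \cite{Demange}, and J.~Dolbeault and M.J.~Esteban \cite{DE}, whose paper is our starting point. Lower bounds by gradient norms are in \cite{Frank,BDS}. All these bounds measure a distance to the constants and therefore degenerate as $p\to q$. For $p=q$, G.~Bianchi and H.~Egnell \cite{BE} answered a question of \cite{BL} by showing that the best constant $\mathsf c_d$ in
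\begin{equation}\label{BE}
\delta(u)\ge\mathsf c_d\,\dist(u,\mathcal M)^2\,,\qquad\dist(u,\mathcal M)^2:=\inf_{v\in\mathcal M}\Q(u-v)\,,
\end{equation}
is positive. T.~K\"onig \cite{Konig1,Konig2} proved that $\mathsf c_d$ is attained and smaller than both $4/(d+4)$ and $2-2^{1-2/d}$. J.~Dolbeault, M.J.~Esteban, A.~Figalli, R.L.~Frank and M.~Loss \cite{DEFFL} obtained the lower bound of the same order,
\begin{equation}\label{DEFFL}
\inf_{d\ge3}\,d\,\mathsf c_d>0\,.
\end{equation}

One can also compare $u$ with a bubble by means of the \emph{relative Fisher information}
\begin{equation}\label{ia}
\fis_a(u):=\iS{\Big|\nabla\frac u{B_a}\Big|^2B_a^2}=\Q(u)-A\iS{B_a^{q-2}\,u^2}\,,\qquad\fis_\star(u):=\inf_{|a|<1}\fis_a(u)\,.
\end{equation}
H\"older's inequality shows that $\delta\le\fis_\star\le\Q$. By conformal invariance, the sharp Aubin inequality recently proved by J.~Wei, Z.~Yan and Z.~Ye \cite{WYY} implies that $\delta\ge(1-2^{-2/d})\,\fis_\star$. The known results thus read
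\[
\frac1{C\,d}\,\dist(u,\mathcal M)^2\le\delta(u)\le\dist(u,\mathcal M)^2\qquad\text{and}\qquad\frac1{C\,d}\,\fis_\star(u)\le\delta(u)\le\fis_\star(u)\,.
\]
In both cases a factor of order $d$ separates the two bounds, and it cannot be removed. Rapidly oscillating perturbations of a bubble saturate the upper bounds, while the sum of two distant bubbles saturates the lower bounds. Moreover, the lower bounds give no information once $\delta(u)$ exceeds a fixed multiple of $\Q(u)/d$.

Our aim is an improved inequality which can be reversed, so that the remainder term accounts for the whole deficit. The example of two bubbles indicates that several bubbles should be allowed, at a price. This point of view was put forward for the Gaussian logarithmic Sobolev inequality by R.~Eldan, J.~Lehec and Y.~Shenfeld \cite{ELS}. They bounded the deficit of a mixture of Gaussians by the Shannon entropy of the weights, and asked for a dimension-free converse.

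\section{Main results}\label{Sec:Main}

A \emph{splitting} of $u\in\HS$ is a finite or infinite sequence of nonnegative functions $u_k\in\HS$ such that
\[
u^2=\sum_ku_k^2\qquad\text{and}\qquad\bc=(c_k)_k\in\ell^2\,,\quad\text{where}\quad c_k=\|u_k\|_q\,.
\]
We write $|\bc|_p$ for the $\ell^p$ norm. From $\sum_ku_k^q\le|u|^q$ and Minkowski's inequality we get $|\bc|_q\le\|u\|_q\le|\bc|_2$. The \emph{entropy of the splitting} is the discrete analogue of $d\,\ent_q$,
\[
\mathsf s(\bc):=\frac d{q-2}\,\big(|\bc|_2^2-|\bc|_q^2\big)\ge0\,.
\]
Our remainder term is
\[
\mathcal R(u):=\inf\Big\{\sum_k\fis_\star(u_k)+\mathsf s(\bc)\;:\;(u_k)_k\text{ is a splitting of }u\Big\}\,.
\]
A constant is called \emph{universal} if it does not depend on $d$, $p$ or $u$.

\begin{theorem}\label{Thm:Main}
There is a universal constant $C$ such that, for any $d\ge3$,
\[
\frac1C\,\mathcal R(u)\le\delta(u)\le\mathcal R(u)\qquad\forall\,u\in\HS\,.
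\]
\end{theorem}

The upper bound is elementary. The lower bound says that every function is made of approximate bubbles, and that the deficit pays both for the errors and for the number of bubbles, with no loss in $d$. To see how $\mathsf s$ counts bubbles, order the pieces so that $c_1\ge c_2\ge\dots$ Then $k\,c_k^q\le|\bc|_q^q$ and
\begin{equation}\label{count}
\mathsf s(\bc)=A\sum_kc_k^2\,\Big(1-\big(c_k/|\bc|_q\big)^{q-2}\Big)\ge A\sum_k\big(1-k^{-2/d}\big)\,c_k^2\,.
\end{equation}
For large $d$, the weight $A\,(1-k^{-2/d})$ is close to $\frac d2\log k$.

\medskip The same remainder governs the subcritical inequalities. The only additional term is a combination of Lebesgue norms.

\begin{theorem}\label{Thm:Sub}
There is a universal constant $C$ such that, for any $d\ge3$, $p\in(1,2^*]$ and $u\in\HS$,
\[
\frac{p-1}C\,\Big(\mathcal R(u)+d\,\big|\ent_{2^*}(u)-\ent_p(u)\big|\Big)\le\delta_p(u)\le\mathcal R(u)+d\,\big|\ent_{2^*}(u)-\ent_p(u)\big|\,.
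\]
\end{theorem}

In the whole range $2\le p\le2^*$, the deficit is therefore known up to a universal factor. The factor $p-1$ is needed: for $u=1+\varepsilon z_1$, the ratio $\delta_p(u)/\delta(u)$ tends to $\frac{(p-1)(d+p)}{(q-1)(d+q)}$ as $\varepsilon\to0$.

\medskip Our third result concerns the classical constant $\mathsf c_d$. Let $d\gamma$ be the standard Gaussian measure and let $\kappa$ be the largest constant such that
\begin{equation}\label{kappa}
\delta_\gamma(v):=\int_{\R^n}|\nabla v|^2\,d\gamma-\frac12\int_{\R^n}v^2\log\frac{v^2}{\|v\|_{\mathrm L^2(\gamma)}^2}\,d\gamma\ge\kappa\inf_{c\in\R,\;b\in\R^n}\big\|v-c\,e^{b\cdot x}\big\|_{\mathrm L^2(\gamma)}^2
\end{equation}
for all $n\ge1$ and all real-valued $v\in\mathrm H^1(\R^n,d\gamma)$. In \cite{DEFFL}, the positivity of $\kappa$ is deduced from \eqref{DEFFL} by letting $d\to\infty$. See \cite{DS} for the existence of optimizers when $n$ is fixed. We prove that nothing is lost in this limit.

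\begin{theorem}\label{Thm:Limit}
The optimal constants in \eqref{BE} and \eqref{kappa} are related by $\displaystyle\lim_{d\to\infty}d\,\mathsf c_d=4\,\kappa$.
\end{theorem}

The new part is the lower bound on $\mathsf c_d$. Almost optimal functions for \eqref{BE} might depend on a growing number of variables and have a vanishing overlap with every bubble. Theorem~\ref{Thm:Main} provides a bubble from which the comparison with $d\gamma$ can start.

\medskip The core of Theorem~\ref{Thm:Main} is a criterion under which one bubble is enough. If $u\ge0$ and $u\not\equiv0$, let $d\rho=\|u\|_q^{-q}\,u^q\,d\mu$ and let $\Lambda(u)$ be the largest constant such that
\begin{equation}\label{gap}
\iS{|\nabla f|^2\,u^2}\ge\Lambda(u)\,\|u\|_q^2\,\Var_\rho(f)\qquad\forall\,f\in\mathrm H^1\cap\mathrm L^\infty(\S^d)\,.
\end{equation}
For a smooth positive $u$ with $\|u\|_q=1$, this is the spectral gap of the conformal metric $u^{q-2}g_{\S^d}$. In particular $\Lambda(B_a)=d$.

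\begin{theorem}\label{Thm:Gap}
For any $\theta\in(0,1]$ there is a constant $C(\theta)$, independent of $d\ge3$, such that
\[
\fis_\star(u)\le C(\theta)\,\delta(u)
\]
for any nonnegative $u\in\HS\setminus\{0\}$ with $\Lambda(u)\ge\theta\,d$.
\end{theorem}

This is a Sobolev counterpart of a Gaussian result of M.~Fathi, E.~Indrei and M.~Ledoux \cite{FIL}. Their proof propagates the spectral gap along a linear flow. The Sobolev deficit is associated with a nonlinear flow, for which we have no such estimate. We use instead the gap to confine $\rho$ to a thin layer of level sets, and run the Euclidean heat flow on the truncated density.

In Section~\ref{Sec:Split} we split any function into pieces with a spectral gap, which reduces Theorem~\ref{Thm:Main} to Theorem~\ref{Thm:Gap}. Theorems~\ref{Thm:Gap}, \ref{Thm:Sub} and~\ref{Thm:Limit} are proved in Sections~\ref{Sec:Heat}, \ref{Sec:Sub} and~\ref{Sec:Limit} respectively. Besides classical inequalities, we rely on \eqref{DEFFL} and, in Section~\ref{Sec:Sub}, on the improved inequalities of \cite{DE}. Elementary facts on the entropies and on conformal invariance are collected in two appendices.

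\section{Splittings and spectral gaps}\label{Sec:Split}

If $u$ has a small spectral gap, then it can be cut into two pieces whose deficits add up to less than $\delta(u)$. A splitting which cannot be improved must therefore consist of pieces with a gap. This is in the spirit of the decomposition of a graph into expanders \cite{KVV}, with the deficit paying for all cuts. We begin with a single cut.

\begin{lemma}\label{Lem:Cut}
Let $u\in\HS$ with $\|u\|_q=1$ and $d\rho=|u|^q\,d\mu$. Let $\phi\in\HS$ take values in $[0,\frac\pi2]$ and assume that $J:=\iS{u^2\,|\nabla\phi|^2}$ is finite. Set
\[
\alpha=\int\sin^q\phi\,d\rho\,,\quad\beta=\int\cos^q\phi\,d\rho\,,\quad\tau=\rho\big(0<\phi<\tfrac\pi2\big)\,,\quad X=A\,\big(\alpha^{2/q}+\beta^{2/q}-1\big)\,.
\]
Then $X\ge0$ and
\begin{gather}
\delta(u\sin\phi)+\delta(u\cos\phi)+X=\delta(u)+J\,,\label{IMS}\\
0\le A\,(1-\alpha-\beta)\le\frac d2\,\tau\,,\qquad X\ge\frac dq\Big(\alpha\log\frac1\alpha+\beta\log\frac1\beta\Big)-\frac d2\,\tau\,.\label{Mix}
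\end{gather}
\end{lemma}

\begin{proof}
Identity \eqref{IMS} amounts to $\Q(u\sin\phi)+\Q(u\cos\phi)=\Q(u)+J$, and $X\ge0$ is Minkowski's inequality. For \eqref{Mix}, use $0\le1-\sin^q\phi-\cos^q\phi\le1-2^{1-q/2}\le\frac{q-2}2$ and $t^{2/q}-t\ge\frac{q-2}q\,t\log\frac1t$.
\end{proof}

\begin{proposition}\label{Prop:Split}
Any $u\in\HS$ has a splitting $(u_k)_{k\ge0}$ such that, with $\bc=(c_k)_{k\ge1}$,
\[
\Phi:=\frac12\,\Q(u_0)+\sum_{k\ge1}\delta(u_k)+\frac12\,\mathsf s(\bc)\le\delta(u)\,,
\]
and such that $\Lambda(u_k)\ge10^{-4}\,d$ whenever $k\ge1$ and $u_k\not\equiv0$.
\end{proposition}

\begin{proof}
We may assume that $u\ge0$. We minimize $\Phi$ over all splittings. The choice $u_1=u$ gives the value $\delta(u)$.

\smallskip\noindent\emph{1) Existence of a minimizer.} Take a minimizing sequence $(u_k^j)_{k\ge0}$ with values $\Phi^j\le\delta(u)$, ordered so that $c_1^j\ge c_2^j\ge\dots$ We have $|\bc^j|_2^2\le\|u\|_q^2+2\,\delta(u)/A$, so that $k\,(c_k^j)^2$ and $\Q(u_k^j)$ are bounded uniformly in $j$ and $k$. Up to a subsequence, for each $k\ge1$, $u_k^j$ converges to some $u_k$ weakly in $\HS$ and a.e. The convergence also holds in $\mathrm L^q$ because $0\le u_k^j\le u$. Since $\sum_kk^{-q/2}<\infty$, we obtain $|\bc^j|_q\to|\bc|_q$.

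Let $r_N^j=\big(u^2-\sum_{k=1}^N(u_k^j)^2\big)^{1/2}$. We use $\delta(u_k^j)+\frac A2\,(c_k^j)^2\ge\frac12\,\Q(u_k^j)$ for $k>N$, and the convexity inequality for gradients
\begin{equation}\label{Convex}
\Q\Big(\big({\textstyle\sum_k}v_k^2\big)^{1/2}\Big)\le\sum_k\Q(v_k)\,.
\end{equation}
This gives
\[
\Phi^j+\frac A2\,|\bc^j|_q^2\ge\frac12\,\Q(r_N^j)+\sum_{k=1}^N\Big(\delta(u_k^j)+\frac A2\,(c_k^j)^2\Big)\,.
\]
Let $j\to\infty$ and then $N\to\infty$. By weak lower semicontinuity of $\Q$, the function $u_0=(u^2-\sum_{k\ge1}u_k^2)^{1/2}$ is in $\HS$ and $(u_k)_{k\ge0}$ is a minimizer.

\smallskip\noindent\emph{2) Cutting a piece.} Let $v=u_k\not\equiv0$ with $k\ge1$. By homogeneity we can assume that $\|v\|_q=1$. Replace $v$ by the two pieces $v\sin\phi$ and $v\cos\phi$, and use the notation of Lemma~\ref{Lem:Cut} for $v$. The sum of the deficits changes by $J-X$ and $A\,|\bc|_2^2$ increases by $X$. By concavity of $t\mapsto t^{2/q}$, the quantity $|\bc|_q^2$ decreases by at most $1-(\alpha+\beta)^{2/q}\le1-\alpha-\beta$. Minimality yields $J\ge\frac12X-\frac A2\,(1-\alpha-\beta)$. If $\rho(\phi>0)\le\frac12$, then $\rho(\phi=\frac\pi2)\le\alpha\le\frac12$. Since $\frac1q\log2>\frac19$, we deduce from \eqref{Mix} that
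\begin{equation}\label{Cheeger}
\iS{v^2\,|\nabla\phi|^2}\ge\frac d2\,\Big(2\,\eta\,\rho\big(\phi=\tfrac\pi2\big)-\rho\big(0<\phi<\tfrac\pi2\big)\Big)\qquad\text{with}\quad\eta=\frac1{18}\,.
\end{equation}

\smallskip\noindent\emph{3) The spectral gap.} We integrate over levels, as in Maz'ya's capacitary method \cite{Mazya}. Let $f\in\mathrm H^1\cap\mathrm L^\infty(\S^d)$ be nonnegative, with $\rho(f>0)\le\frac12$ and $\iS{v^2\,|\nabla f|^2}<\infty$. For $t>0$, let $\phi_t=\frac\pi2\min\big\{1,(f^2-t)_+/(\eta\,t)\big\}$. Then $\phi_t=\frac\pi2$ if $t\le f^2/(1+\eta)$, $\phi_t=0$ if $t\ge f^2$, and $\int_0^\infty|\nabla\phi_t|^2\,dt=\pi^2\,|\nabla f|^2/\eta$. Integrating \eqref{Cheeger} in $t$, we find
\[
\frac{\pi^2}\eta\iS{v^2\,|\nabla f|^2}\ge\frac d2\,\frac\eta{1+\eta}\int f^2\,d\rho\,.
\]
For a general $f$, apply this to $(f-f_0)_\pm$, where $f_0$ is a median of $f$ under $\rho$. We obtain $\Lambda(v)\ge\frac{\eta^2\,d}{2\,\pi^2(1+\eta)}\ge10^{-4}\,d$.
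\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, assuming Theorem~\ref{Thm:Gap}]
For any splitting, \eqref{Convex} and $\|u\|_q\ge|\bc|_q$ give
\[
\delta(u)\le\sum_k\delta(u_k)+\mathsf s(\bc)\le\sum_k\fis_\star(u_k)+\mathsf s(\bc)\,,
\]
so that $\delta\le\mathcal R$. Conversely, take the splitting of Proposition~\ref{Prop:Split}. The piece $u_0$ adds at most $\fis_\star(u_0)+A\,c_0^2\le2\,\Q(u_0)$ to the cost. Hence
\[
\mathcal R(u)\le2\,\Q(u_0)+C(10^{-4})\sum_{k\ge1}\delta(u_k)+\mathsf s(\bc)\le\max\big\{4,C(10^{-4})\big\}\,\delta(u)\,.\qedhere
\]
\end{proof}

\section{Heat flow and stability under a spectral gap}\label{Sec:Heat}

This section is devoted to Theorem~\ref{Thm:Gap}. For a probability density $\nu$ on $\R^d$ with $\sqrt\nu\in\mathrm H^1(\R^d)$ and $\nu\log\nu\in\mathrm L^1(\R^d)$, let
\[
H(\nu)=-\int\nu\log\nu\,dx\,,\qquad I(\nu)=\int|\nabla\log\nu|^2\,\nu\,dx\,,\qquad\mathcal S(\nu)=H(\nu)+\frac d2\log\frac{I(\nu)}{2\pi e\,d}\,.
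\]
The Euclidean logarithmic Sobolev inequality \cite{Stam,Gross} states that $\mathcal S(\nu)\ge0$. The next lemma is a way of using the remainder term in the \emph{carr\'e du champ} method. The identities in its proof are known: see \cite{BakryEmery} and, in stochastic form, \cite[Section~3]{ELS}. Matrices are measured in the Hilbert--Schmidt norm.

\begin{lemma}\label{Lem:Heat}
Assume moreover that $\nu$ has compact support, and let $\sigma=\sqrt{d/I(\nu)}$. There is a smooth map $w:\R^d\to\R^d$ such that
\[
\int\Big(\big|\sigma\,\nabla\log\nu+\tfrac x\sigma-w\big|^2+\sigma^2\,|\nabla w|^2\Big)\,\nu\,dx\le8\,\mathcal S(\nu)\,.
\]
\end{lemma}

\begin{proof}
By scaling we can take $\sigma=1$. Let $X$ have density $\nu$, let $Z$ be an independent standard Gaussian vector and let $\nu_t$ be the density of $X_t=X+\sqrt t\,Z$. For $t>0$ we have the classical identities $\frac d{dt}H(\nu_t)=\frac12\,I(\nu_t)$, $\frac d{dt}I(\nu_t)=-\int|\nabla^2\log\nu_t|^2\,\nu_t\,dx$ and
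\[
\nabla\log\nu_t(X_t)=\E\big[\nabla\log\nu(X)\,\big|\,X_t\big]=-\,t^{-1/2}\,\E\big[Z\,\big|\,X_t\big]\,.
\]
Let $w_t(x)=x+(1+t)\,\nabla\log\nu_t(x)$ and $V=\nabla\log\nu(X)-\sqrt t\,Z$. Then $w_0(X)-w_t(X_t)=V-\E[V\,|\,X_t]$, so that
\begin{align*}
F(t)&:=\E\,|w_0(X)-w_t(X_t)|^2=(1+t)\,d-(1+t)^2\,I(\nu_t)\,,\\
F'(t)&=d-2\,(1+t)\,I(\nu_t)+(1+t)^2\int|\nabla^2\log\nu_t|^2\,\nu_t\,dx=\E\,|\nabla w_t(X_t)|^2\,.
\end{align*}
Since $H(\nu_T)\ge\frac d2\log(2\pi e\,T)$, we have
\[
\int_0^\infty\frac{F(t)\,dt}{2\,(1+t)^2}=\lim_{T\to\infty}\Big(\frac d2\log(1+T)-H(\nu_T)+H(\nu)\Big)\le\mathcal S(\nu)\,.
\]
As $F$ is nonnegative and nondecreasing, $F(1)\le4\,\mathcal S(\nu)$ and $\int_0^1(F+F')\,dt\le8\,\mathcal S(\nu)$. By Fubini's theorem, $w=w_t(\cdot+\sqrt t\,y)$ has the required property for some $t\in(0,1)$ and $y\in\R^d$.
\end{proof}

In the rest of this section we assume that
\[
u\ge0\,,\qquad\|u\|_q=1\,,\qquad\Lambda(u)\ge\theta\,d\,,\qquad D:=\delta(u)/d\,,
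\]
and $C$ denotes constants which depend only on $\theta$. Let $\ell_a=\log(u/B_a)$, which is finite $\rho$-a.e. We apply \eqref{gap} to truncations of $\ell_a$, and rewrite \eqref{ia}, to obtain
\begin{equation}\label{ell}
\Var_\rho(\ell_a)\le\frac{\fis_a(u)}{\theta\,d}\,,\qquad\fis_a(u)=\delta(u)+A\int\big(1-e^{-(q-2)\,\ell_a}\big)\,d\rho\le d\,\Big(D+\int\ell_a\,d\rho\Big)\,.
\end{equation}
Thus $\ell_a$ is concentrated, and it is enough to bound it from above on a fixed fraction of the mass.

\begin{proposition}\label{Prop:Large}
Under these assumptions, $\fis_\star(u)\le C\,d\,(D+1)$.
\end{proposition}

\begin{proof}
Since $\fis_\star(u)\le\Q(u)=d\,D+A$, there is nothing to prove unless $D\le d$ and $d\ge100/\theta$, which we assume. Let
\[
\varepsilon=\sqrt{100/(\theta\,d)}\le1\,.
\]
Let $U$ be the stereographic image of $u$ (see Appendix~\ref{App:Stereo}) and let $P=U^{-2/(d-2)}$, $Y=\log P$. These functions are finite $\rho$-a.e. We identify $\rho$ with the density $\rho=P^{-d}/|\S^d|$ on $\R^d$. Then
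\begin{equation}\label{flat}
M:=\int|\nabla P|^2\,\rho\,dx=\frac d{d-2}\Big(1+\frac{4\,D}{d-2}\Big)\le8\,,\qquad\Var_\rho(f)\le\frac1{\theta\,d}\int P^2\,|\nabla f|^2\,\rho\,dx
\end{equation}
for any bounded $f$ with $\nabla f\in\mathrm L^2(\R^d)$. By truncation, $\Var_\rho(Y)\le M/(\theta\,d)$. A dilation of $\R^d$ adds a constant to $Y$, so by conformal invariance we can assume that $\int Y\rho\,dx=0$. Then $\rho(|Y|>\varepsilon)\le M/100<1/8$.

\smallskip\noindent\emph{1) Localization to a layer.} We claim that there is a compactly supported $\eta\in\mathrm H^1(\R^d)$ with $0\le\eta\le1$, which vanishes where $|Y|\ge4$, such that $\nu=\eta^2\rho/\int\eta^2\rho\,dx$ satisfies $\sqrt\nu\in\mathrm H^1(\R^d)$ and
\begin{equation}\label{layer}
\int\eta^2\rho\,dx>\frac78\,,\qquad\int P^2\,|\nabla\eta|^2\,\rho\,dx<\frac{\theta\,d}8\,,\qquad I(\nu)<C\,d^2\,,\qquad\mathcal S(\nu)<C\,(D+1)\,.
\end{equation}
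Let $\zeta$ be the even continuous function equal to $1$ on $[0,2\varepsilon]$, to $0$ on $[3\varepsilon,\infty)$, and affine in between. Then $\int\zeta^2=\frac{14}3\,\varepsilon$ and $\int\zeta'^2=2/\varepsilon$. For $s\in\R$ set
\[
\eta_s=\zeta(Y-s)\,,\qquad N(s)=\int\eta_s^2\,\rho\,dx\,,\qquad\nu_s=\eta_s^2\,\rho/N(s)\,.
\]
We denote by $\langle\cdot\rangle$ the average with respect to the probability measure $N(s)\,ds/\int\zeta^2$. This is the law of $Y-r$, where $Y$ is taken under $\rho$ and $r$ is independent with density proportional to $\zeta^2$. Hence $\langle s\rangle=0$, and clearly $\langle\nu_s\rangle=\rho$. From $H(\nu_s)\le-\int\nu_s\log\rho\,dx=\log|\S^d|+d\int Y\nu_s\,dx$ we get
\[
\big\langle H(\nu_s)\big\rangle\le\log|\S^d|\,.
\]
Next, $\nabla\log\nu_s=\big(2\,\frac{\zeta'}\zeta(Y-s)-d\big)\,e^{-Y}\,\nabla P$. Fubini's theorem gives
\[
\big\langle e^{2s}I(\nu_s)\big\rangle=M\,\frac{\int e^{-2r}\,(d\,\zeta-2\,\zeta')^2\,dr}{\int\zeta^2\,dr}\le M\cosh(6\varepsilon)\,\Big(d^2+\frac2{\varepsilon^2}\Big)\le M\,d^2\,e^{C/d}\,.
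\]
Here we dropped the cross term $-4\,d\int e^{-2r}\zeta\,\zeta'\,dr=-4\,d\int e^{-2r}\zeta^2\,dr$ and used that $\zeta$ is even. By Stirling's formula,
\begin{equation}\label{Stirling}
|\S^d|\le C\,(2\pi e/d)^{d/2}\,.
\end{equation}
Jensen's inequality, $\langle s\rangle=0$ and the value of $M$ now yield
\[
\big\langle\mathcal S(\nu_s)\big\rangle\le\log|\S^d|+\frac d2\log\frac{M\,d}{2\pi e}+C\le\frac d2\log M+C\le C\,(D+1)\,.
\]

If $|s|\le\varepsilon$, then $\eta_s=1$ where $|Y|\le\varepsilon$, so that $N(s)>7/8$. The interval $[-\varepsilon,\varepsilon]$ therefore has probability at least $3/8$. Since $\mathcal S\ge0$, it contains some $s$ such that $\mathcal S(\nu_s)\le C\,(D+1)$. For this $s$, the function $\eta_s$ vanishes where $|Y|\ge4$, and
\[
\int P^2\,|\nabla\eta_s|^2\,\rho\,dx\le\frac M{\varepsilon^2}<\frac{\theta\,d}8\,,\qquad I(\nu_s)\le\frac87\,e^8\,\Big(d+\frac2\varepsilon\Big)^2M\le C\,d^2\,.
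\]
Finally, $\eta_s$ and $\eta_s\sqrt\rho$ are bounded, belong to $\mathrm H^1(\R^d)$ and vanish outside a set of finite measure. If we multiply $\eta_s$ by a standard cut-off function on a ball of radius tending to infinity, the four quantities in \eqref{layer} therefore converge. This proves the claim.

\smallskip\noindent\emph{2) The map $w$ concentrates.} Let $\sigma$ and $w$ be given by Lemma~\ref{Lem:Heat}. By \eqref{layer}, $d\,\sigma^2\ge1/C$. For $R\ge1$ and $y\in\R^d$, apply \eqref{flat} to the real and imaginary parts of $\eta\,e^{i\,y\cdot w/R}$ and integrate with respect to $d\gamma(y)$. Since $\eta^2\rho\le\nu$, we obtain
\[
\int\eta^2\,d\rho-\iint\eta(x)\,\eta(x')\,e^{-\frac{|w(x)-w(x')|^2}{2R^2}}\,d\rho(x)\,d\rho(x')\le\frac18+\frac{8\,e^8\,\mathcal S(\nu)}{\theta\,d\,\sigma^2R^2}\,.
\]
Choose $R^2=C\,(D+1)$ with $C$ so large that the last term is at most $1/4$. The double integral then exceeds $1/2$. Hence there is $b\in\R^d$ such that $\psi=\exp\big(-|w-b|^2/(2R^2)\big)$ satisfies $\int\eta\,\psi\,d\rho\ge1/2$, and so $\int\eta^2\psi^2\,d\rho\ge1/4$. The probability density $\widetilde\nu$ proportional to $\eta^2\psi^2\rho$ satisfies
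\[
\widetilde\nu\le4\,\rho\qquad\text{and}\qquad\widetilde\nu\le4\,\psi^2\,\nu\,.
\]
Let $G$ be the Gaussian density with mean $\sigma\,b$ and covariance $\sigma^2\,\mathrm{Id}$. We have
\[
\sigma\,\Big|\nabla\log\frac{\widetilde\nu}G\Big|\le\big|\sigma\,\nabla\log\nu+\tfrac x\sigma-w\big|+|w-b|+\frac{2\,\sigma}{R^2}\,|\nabla w|\,|w-b|\qquad\text{and}\qquad\psi\,|w-b|\le R\,.
\]
By the Gaussian logarithmic Sobolev inequality and Lemma~\ref{Lem:Heat},
\begin{equation}\label{KL}
\int\widetilde\nu\,\log\frac{\widetilde\nu}G\,dx\le\frac{\sigma^2}2\int\Big|\nabla\log\frac{\widetilde\nu}G\Big|^2\,\widetilde\nu\,dx\le C\,\big(\mathcal S(\nu)+R^2\big)\le C\,(D+1)\,.
\end{equation}

\smallskip\noindent\emph{3) From the Gaussian to a bubble.} Let $\lambda=\sigma\sqrt d$ and $t=|x-\sigma\,b|^2/\lambda^2$. There is a bubble $B_a$ whose stereographic image has center $\sigma\,b$ and scale $\lambda$. The density corresponding to $B_a^q\,d\mu$ is
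\[
\rho_a=\frac1{|\S^d|\,\lambda^d}\,\Big(\frac{1+t}2\Big)^{-d}\ge\frac{e^{-d\,(t-1)/2}}{|\S^d|\,\lambda^d}=\frac{(2\pi e/d)^{d/2}}{|\S^d|}\,G\ge\frac GC\,,
\]
by \eqref{Stirling}. Since $q\,\ell_a=\log(\rho/\rho_a)$ and $\int\widetilde\nu\log(\rho/\widetilde\nu)\,dx\le0$, we deduce from \eqref{KL} that $\int\ell_a\,\widetilde\nu\,dx\le C\,(D+1)$. As $\widetilde\nu\le4\rho$, the means of $\ell_a$ under $\rho$ and $\widetilde\nu$ differ by at most $2\Var_\rho(\ell_a)^{1/2}$. By \eqref{ell},
\[
\frac{\fis_a(u)}d\le C\,(D+1)+2\,\sqrt{\frac{\fis_a(u)}{\theta\,d}}\,,
\]
and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Gap}]
By Proposition~\ref{Prop:Large}, we only have to consider the case where $D$ is smaller than a universal constant of our choice. By \eqref{DEFFL} and Sobolev's inequality, there are $c\in\R$ and $a$ such that $\|u-c\,B_a\|_q^2\le C\,D$ with $C$ universal. We can take $c\ge0$ because $u\ge0$, and then $|c-1|\le\|u-c\,B_a\|_q$. After a conformal transformation, we can thus assume that
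\[
\|u-1\|_q^2\le C\,D\le\tfrac1{16}\,.
\]
Then $\rho(u>2)\le(2\,\|u-1\|_q)^q\le1/2$. Hence $f=\log_+(u/2)$ satisfies
\[
\int f^2\,d\rho\le2\,\Var_\rho(f)\le\frac{2\,\fis(u)}{\theta\,d}\,.
\]
Let $T=e^{16/\theta}$ and let $g_q$ be as in Appendix~\ref{App:Entropy}. We have $g_q(t)\le T^5\,(t-1)^2$ if $t\le T$, and $g_q(t)\le t^q\log t\le\frac4{\log T}\,t^q\log^2(t/2)$ if $t>T$. By \eqref{eg},
\[
\fis(u)=\delta(u)+d\iS{g_q(u)}\le\delta(u)+C\,T^5\,d\,D+\frac12\,\fis(u)\,.
\]
Therefore $\fis_\star(u)\le\fis(u)\le C\,\delta(u)$.
\end{proof}

The proof of Theorem~\ref{Thm:Main} is now complete as well.

\section{Subcritical inequalities}\label{Sec:Sub}

From now on $C$ denotes universal constants, unless stated otherwise. Since $\delta_p-\delta=d\,(\ent_q-\ent_p)$, Theorem~\ref{Thm:Sub} follows at once from Theorem~\ref{Thm:Main} and from the following comparison of the deficits.

\begin{proposition}\label{Prop:Compare}
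For any $d\ge3$, $p\in(1,q]$ and $u\in\HS$, we have $(p-1)\,\delta(u)\le C\,\delta_p(u)$.
\end{proposition}

We need two known improved inequalities, in which we keep track of $p$ and $d$. The first one comes from \cite{DE}. The second one is of the type obtained in \cite{BDS}. Let $\Pi_k$ be the projection onto the spherical harmonics of degree $k$, and let $\Pi=\sum_{k\ge2}\Pi_k$.

\begin{lemma}\label{Lem:Known}
If $1<p<q$, $p\ne2$ and $\|u\|_q=1$, then
\[
\delta_p(u)\ge\frac3{100}\,d\,(p-1)\,(q-p)\,\ent_p(u)^2\qquad\text{and}\qquad\delta_p(u)\ge\frac19\,d\,(q-p)\,\|\Pi u\|_2^2\,.
\]
\end{lemma}

\begin{proof}
After completing a square, the coefficient $\gamma(\beta)/\beta^2$ of \cite[Section~4]{DE} becomes
\[
\Gamma(\beta)=\Gamma_0-\Big(\frac1\beta-1+\frac{p-1}{d+2}\Big)^2\qquad\text{with}\qquad\Gamma_0=\frac{d\,(d-2)}{(d+2)^2}\,(p-1)\,(q-p)\,.
\]
Assume that $\Gamma(\beta)\ge0$ and that either $\beta=1$, or $p>2$, $\beta>1$ and $(4-p)\,\beta\le2$. It is shown in \cite[Lemmas~6 and~7, and proof of Theorem~14]{DE} that $\fis(u)\ge d\,\varphi\big(\ent_p(u)\big)$ whenever $\|u\|_p=1$, where
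\[
\varphi'(s)=1+\Gamma(\beta)\,\big(1-(p-2)\,s\big)^{-\omega}\,\varphi(s)\,,\qquad\varphi(0)=0\,,
\]
with $\omega=1$ if $\beta=1$ and some $\omega>0$ otherwise. Inserting $\varphi(s)\ge s$ in this equation and using homogeneity, we get
\[
\delta_p(u)\ge\frac d2\,\Gamma(\beta)\,\frac{\ent_p(u)^2}{\max\{\|u\|_2^2,\|u\|_p^2\}}\ge\frac d2\,\Gamma(\beta)\,\frac{\ent_p(u)^2}{\|u\|_q^2}\,.
\]
If $p\ge2+2/d$, then $\beta=(d+2)/(d+3-p)$ is admissible and $\Gamma(\beta)=\Gamma_0$. If $p<2+2/d$, then $d\,(d-2)\,(q-p)\ge2\,d+4\ge2\,(p-1)$, so that $\Gamma(1)\ge\Gamma_0/2$. As $d\,(d-2)/(d+2)^2\ge3/25$, the first inequality follows.

The sharp Hardy--Littlewood--Sobolev inequality if $p<2$, and its dual if $p>2$, can be written as in \cite{Lieb,Beckner}:
\[
\ent_p(u)\le\sum_{k\ge1}\frac{\xi_k-1}{p-2}\,\|\Pi_ku\|_2^2\,,\qquad\xi_k=\prod_{j=0}^{k-1}\frac{d\,(p-1)+p\,j}{d+p\,j}\,.
\]
Hence $\delta_p(u)\ge\sum_{k\ge1}\epsilon_k\,\|\Pi_ku\|_2^2$ with $\epsilon_k=k\,(k+d-1)-d\,\frac{\xi_k-1}{p-2}$. We compute
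\[
\epsilon_1=0\,,\qquad\epsilon_2=\frac{(d+1)\,(d-2)}{d+p}\,(q-p)\ge\frac d9\,(q-p)\,,\qquad\epsilon_{k+1}-\epsilon_k=d+2k-\frac{d^2\,\xi_k}{d+p\,k}\,.
\]
It remains to check that $d^2\,\xi_k\le(d+2k)\,(d+p\,k)$. This holds for $k=0$. If it holds for $k$, then using twice that $d\,(p-2)\le2p$, we obtain
\[
d^2\,\xi_{k+1}\le(d+2k)\,(d+p\,k+2p)\le(d+2k+2)\,(d+p\,k+p)\,.\qedhere
\]
\end{proof}

Both bounds vanish like $q-p$ as $p\to q$. This is exactly what is needed, because $\ent_p-\ent_q$ carries the same factor.

\begin{proof}[Proof of Proposition~\ref{Prop:Compare}]
We can assume that $u\ge0$, $\|u\|_q=1$, $p<q$ and, by continuity, that $p\ne2$. Let $K=(g_p-g_q)/(q-p)$. By \eqref{eg},
\[
\ent_p(u)-\ent_q(u)\le(q-p)\iS{K(u)}\,.
\]
By \eqref{gprime},
\[
K'(t)=-\,\frac{2\,t}{q-p}\int_p^q\int_0^{\log t}y\,e^{(s-2)\,y}\,dy\,ds\le0\,.
\]
Hence $K\le K(0)=1/(p\,q)\le1$. Moreover $K(1+r)=-\,r^3/3+O(r^4)$ for $|r|\le1/2$, uniformly in $1<p<q\le6$. It follows that
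\[
K(1+r)\le\chi(r)+C\min\{r^4,1\}\quad\forall\,r\ge-1\,,\qquad\text{where}\quad\chi(r)=-\,\frac{r^3}{3\,(1+r^4)}\,.
\]
The function $\chi$ is odd and satisfies $|\chi'(r)|\le C\,r^2$ and $|\chi''|\le C$. Write $u=1+r_1+r_2$ with $r_1=\Pi_1u$. A Taylor expansion at $r_1$ gives $K(u)\le\chi(r_1)+C\,(r_1^4+r_2^2)$. The integral of $\chi(r_1)$ vanishes by antipodal symmetry, and $\|r_1\|_4^4\le3\,\|r_1\|_2^4$.

Let $\mathsf j=\min\{1,\fis(u)/d\}$ and $\bar u=\iS u\in[0,1]$. The Poincar\'e and Sobolev inequalities give $\|r_1\|_2^2\le\mathsf j$ and
\[
1-\bar u\le\big(1-\|u\|_2^2\big)+\big(\|u\|_2^2-\bar u^2\big)\le5\,\mathsf j\,.
\]
Since $\|r_2\|_2^2=(1-\bar u)^2+\|\Pi u\|_2^2$, we arrive at
\[
\delta(u)-\delta_p(u)=d\,\big(\ent_p(u)-\ent_q(u)\big)\le C\,d\,(q-p)\,\big(\mathsf j^2+\|\Pi u\|_2^2\big)\,.
\]
From $\fis/d=\ent_p+\delta_p/d$ we get $\mathsf j^2\le2\,\ent_p(u)^2+2\,\delta_p(u)/d$. By Lemma~\ref{Lem:Known}, the right-hand side is at most $C\,\delta_p(u)/(p-1)$.
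\end{proof}

\section{The Bianchi--Egnell constant in large dimensions}\label{Sec:Limit}

Let $D(u)=\delta(u)/d$, $E_b(x)=e^{b\cdot x-|b|^2}$, and define the overlaps
\[
\m(u)=\sup_{|a|<1}\Big|\iS{u\,B_a^{q-1}}\Big|\,,\qquad\m_\gamma(v)=\sup_b\Big|\int v\,E_b\,d\gamma\Big|\,.
\]
The infimum in \eqref{kappa} equals $\|v\|_{\mathrm L^2(\gamma)}^2-\m_\gamma(v)^2$. The function $v=\big(\frac12E_b^2+\frac12E_{-b}^2\big)^{1/2}$ has norm $1$, deficit at most $\frac12\log2$, and $\m_\gamma(v)^2\to\frac12$ as $|b|\to\infty$. Hence
\begin{equation}\label{log2}
\kappa\le\log2\,.
\end{equation}
The equation for $B_a$ shows that $\dist(u,\mathcal M)^2=\Q(u)-A\,\m(u)^2$. Therefore
\[
\frac1{\mathsf c_d}=1+\frac{d-2}{4\,\kappa_d}\qquad\text{with}\qquad\kappa_d:=\inf_{u\notin\mathcal M}\frac{D(u)}{\|u\|_q^2-\m(u)^2}\,,
\]
and we have to prove that $\kappa_d\to\kappa$. To a function $u$ on $\S^d$ we associate $\widetilde u(x)=u(x/|x|)$ on $\R^{d+1}$.

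\begin{lemma}\label{Lem:Gauss}
Fix $R\ge1$ and let $d\to\infty$.
\begin{enumerate}
\item[\rm(i)] If $u=u_d$ is such that $\|u\|_\infty$ and $\fis(u)/d$ stay bounded, then $\delta_\gamma(\widetilde u)-D(u)\to0$ and $\|\widetilde u\|_{\mathrm L^2(\gamma)}-\|u\|_q\to0$.
\item[\rm(ii)] Uniformly in $|b|\le R$, with $a=2b/\sqrt d$, the norm $\|B_a^{q-1}\|_4$ stays bounded and $\big\|\widetilde B_a^{q-1}-E_b\big\|_{\mathrm L^2(\gamma)}\to0$.
\item[\rm(iii)] If $d$ is large, $|a|\ge2R/\sqrt d$ and $|b|\ge R$, then for any $u$
\[
\max\Big\{\iS{|u|\,B_a^{q-1}}\,,\int|\widetilde u|\,E_b\,d\gamma\Big\}\le\sup_{\mu(F)\le R^{-2}}\|u\,\mathbf 1_F\|_q+\frac{\|u\|_q}R\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\int|\nabla\widetilde u|^2\,d\gamma=\fis(u)/(d-1)$, and $\widetilde u$ has the same law as $u$. The claim follows from \eqref{eg}, since $h_q(t)\to t^2\log t$ uniformly on bounded subsets of $[0,\infty)$.

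(ii) Since $|x|^2/d\to1$ in probability, the difference between
\[
\log\widetilde B_a^{q-1}=\tfrac{d+2}4\log\big(1-|a|^2\big)-\tfrac{d+2}2\log\big(1-a\cdot x/|x|\big)
\]
and $b\cdot x-|b|^2$ tends to $0$ in probability. For large $d$, we have $B_a^{q-1}(z)\le\exp\big(2\sqrt d\,|b\cdot z|\big)$, which is bounded in $\mathrm L^4$. So is $E_b$, whence the convergence in $\mathrm L^2$.

(iii) Let $e$ be the direction of $a$, or of $b$, and let $F=\{z:e\cdot z>R/\sqrt d\}$. By Chebyshev's inequality, $\mu(F)\le R^{-2}$. The law of $e\cdot z$ under $B_a^q\,d\mu$ is the law of $(e\cdot z+|a|)/(1+|a|\,e\cdot z)$ under $d\mu$. Hence $\int_{F^c}B_a^q\,d\mu\le\mu(e\cdot z\le-R/\sqrt d)\le R^{-2}$. The measure $E_b^2\,d\gamma$ is the Gaussian centered at $2b$. The mass it gives to $\{x/|x|\notin F\}$ decreases with $|b|$, and for $|b|=R$ it converges to $\gamma(x_1\le-R)<R^{-2}$. We conclude by H\"older's inequality on $F$ and on $F^c$.
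\end{proof}

Next we treat functions close to $\mathcal M$. The idea of decomposing the perturbation according to its size is taken from \cite{DEFFL}.

\begin{lemma}\label{Lem:Local}
Let $u=u_d\notin\mathcal M$ satisfy $\|u\|_q=1$ and $\m(u)\to1$ along a sequence $d\to\infty$. Then $\liminf D(u)/\big(1-\m(u)^2\big)\ge1$.
\end{lemma}

\begin{proof}
We can assume that $D(u)\to0$. The supremum which defines $\m(u)$ is attained, because $B_a^{q-1}$ tends weakly to $0$ in $\mathrm L^{q/(q-1)}$ as $|a|\to1$. By conformal invariance we can assume that it is attained at $a=0$. After multiplying $u$ by a constant, we have $u=1+r$ with $\Pi r=r$, $\m(u)=1$ and $\|u\|_q\to1$. Since $A\,\|r\|_q^2\le\Q(r)=\delta(u)+A\,(\|u\|_q^2-1)$, we know that $\|r\|_q\to0$.

Fix $\tau\in(0,1/4)$. Let $r'$ be the truncation of $r$ to $[-\tau,\tau]$, $r''=r-r'$ and $y=\|r''\|_q$, so that $y\to0$. With $C_\tau$ depending only on $\tau$, we have pointwise
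\begin{equation}\label{pointwise}
g_q(|1+r|)\le(1+C\,\tau)\,r^2+h_q(|r''|)+C_\tau\,|r''|^q\,.
\end{equation}
Indeed, let $s=|r''|$. If $s\le\tau^2$, then $|r|\le2\tau$ and $g_q(1+r)\le(1+C\,\tau)\,r^2$, while $h_q(s)\ge s^2\log s\ge-s^{3/2}\ge-\tau\,r^2$. If $s>\tau^2$, then $|1+r|\le s+2$ and $g_q(|1+r|)\le1+h_q(s+2)\le1+h_q(s)+6\,(s+2)^q$.

Sobolev's inequality for $r''$ reads
\[
\frac{\fis(r'')}d\ge\iS{h_q(|r''|)}+\Theta\,y^2\qquad\text{with}\qquad\Theta=\frac{1-y^{q-2}}{q-2}\to\infty\,.
\]
Moreover $\fis(r')/d\ge2\,\|\Pi r'\|_2^2\ge2\,(1-\tau)\,\|r\|_2^2-2\,y^2/\tau$. Combining these estimates with $\fis(u)=\fis(r')+\fis(r'')$, \eqref{eg} and \eqref{pointwise}, we obtain
\[
D(u)\ge(1-C\,\tau)\,\|r\|_2^2+(\Theta-C_\tau)\,y^2\,.
\]
By \eqref{eg} and \eqref{pointwise} again, $\|u\|_q^2-1=\|r\|_2^2+(q-2)\,\ent_q(u)\le\big(1+o(1)\big)\,\|r\|_2^2+C_\tau\,y^2$. The lower limit of the quotient is thus at least $1-C\,\tau$, and $\tau$ is arbitrary.
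\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Limit}]
The upper bound is the limiting argument of \cite{DEFFL}. Let $v\in C_c^\infty(\R^n)$ and $u(z)=v(\sqrt d\,z_1,\dots,\sqrt d\,z_n)$. As $d\to\infty$, we have $D(u)\to\delta_\gamma(v)$, $\|u\|_q\to\|v\|_{\mathrm L^2(\gamma)}$ and $\|\widetilde u-v\|_{\mathrm L^2(\gamma)}\to0$. Adding variables does not change $\m_\gamma(v)$, so Lemma~\ref{Lem:Gauss}, (ii)--(iii), gives $\limsup\m(u)\le\m_\gamma(v)$. Hence \eqref{kappa} holds for $v$ with the constant $\limsup\kappa_d$. By density, $\limsup\kappa_d\le\kappa$.

Assume now, for a contradiction, that $\kappa_-:=\liminf\kappa_d<\kappa$. Along a sequence of dimensions, take $u=u_d$ such that
\[
\|u\|_q=1\,,\qquad\frac{D(u)}{1-\m(u)^2}\to\kappa_-\,,\qquad\m(u)\to m\,.
\]
By \eqref{log2} we can assume that $D(u)\le1$, and Lemma~\ref{Lem:Local} shows that $m<1$.

\smallskip\noindent\emph{1) Choice of a bubble.} By Theorem~\ref{Thm:Main}, $u$ has a splitting with $c_1\ge c_2\ge\dots$ and $\fis_\star(u_1)+\mathsf s(\bc)\le C\,d$. As $|\bc|_2\ge1$, we have $|\bc|_q^2\ge1-C/d$, and \eqref{count} gives $(c_1/|\bc|_q)^{q-2}\ge1-C/d$. Hence $c_1\ge1/C$ for large $d$. After a conformal transformation, $\fis(u_1)\le C\,d$. By \eqref{GNS} with $p=q$ and $p=2$, we get $\|u_1\|_2\ge1/C$ and $\iS{u_1^2\log_+u_1}\le C$. Since $|u|\ge u_1$, there is a universal $t_0>0$ such that $\mu(|u|\ge t_0)\ge t_0$.

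Up to a subsequence, the law of $|u|$ under $d\rho=|u|^q\,d\mu$ converges weakly to a probability measure $\varpi$ on $[0,\infty]$. As $\rho(|u|\le T)\ge t_0^q\,(t_0-T^{-2})$, we have
\[
W:=\varpi\big([0,\infty)\big)>0\,.
\]

\smallskip\noindent\emph{2) Separation of the large values.} For $L\ge4$, let
\[
\phi=\tfrac\pi2\min\big\{1,(\log|u|-L)_+/L\big\}\,,\qquad u'=u\cos\phi\,,\qquad u''=u\sin\phi\,,\qquad\mathcal E(L)=\int_{|u|<e^L}|\nabla u|^2\,d\mu\,.
\]
In Lemma~\ref{Lem:Cut} we have $J\le3\,L^{-2}\,\mathcal E(2L)$. Since $|u'|\le e^{2L}$, \eqref{eg} gives $\ent_q(u')\le2L+1$. By \eqref{IMS},
\[
\mathcal E(L)\le\fis(u')\le\delta(u)+J+d\,\ent_q(u')\le4\,d\,L+3\,L^{-2}\,\mathcal E(2L)\,.
\]
The finite number $\mathcal E_*=\sup_{L\ge4}\mathcal E(L)/L$ thus satisfies $\mathcal E_*\le4\,d+\frac38\,\mathcal E_*$. We conclude that $J\le C\,d/L$ and $\fis(u')\le C\,d\,L$.

From now on, $o(1)$ denotes quantities which vanish when $d\to\infty$ and then $L\to\infty$. By definition of $W$, we have $\|u'\|_q^2=W+o(1)$, $\|u''\|_q^2=1-W+o(1)$ and $\rho(0<\phi<\frac\pi2)=o(1)$. Since $W\log\frac1W+(1-W)\log\frac1{1-W}\ge2\min\{W,1-W\}\log2$, Lemma~\ref{Lem:Cut} yields
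\begin{equation}\label{dichotomy}
\kappa_-\,(1-m^2)\ge D(u')+D(u'')+\min\{W,1-W\}\,\log2+o(1)\,.
\end{equation}

\smallskip\noindent\emph{3) The overlaps.} We claim that
\begin{equation}\label{overlaps}
\m_\gamma\big(\widetilde{u'}\big)\le m+o(1)\qquad\text{and}\qquad\m(u'')\le m+o(1)\,.
\end{equation}
Fix $R\ge1$. If $|b|\le R$ and $a=2b/\sqrt d$, H\"older's inequality and Lemma~\ref{Lem:Gauss}, (ii), give
\[
\int_{|u|>e^L}|u|\,B_a^{q-1}\,d\mu\le\|B_a^{q-1}\|_4\,e^{-L/2}=o(1)\,.
\]
Hence, uniformly in such $b$, $\int\widetilde{u'}\,E_b\,d\gamma=\iS{u\,B_a^{q-1}}+o(1)$ and $\iS{u''B_a^{q-1}}=o(1)$. For the other values of $a$ and $b$, we apply Lemma~\ref{Lem:Gauss}, (iii), to $u'$ and observe that $|u-u''|\le|u'|$. It remains to notice that
\[
\limsup_{d\to\infty}\sup_{\mu(F)\le R^{-2}}\|u'\,\mathbf 1_F\|_q^q\le R^{-1}+\varpi\big([\sqrt R,\infty)\big)\,.
\]
The right-hand side does not depend on $L$ and tends to $0$ as $R\to\infty$. This proves \eqref{overlaps}.

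\smallskip\noindent\emph{4) Conclusion.} Assume first that $W\ge1/2$. By Lemma~\ref{Lem:Gauss}, (i), \eqref{kappa} and \eqref{overlaps}, we have $D(u')\ge\kappa\,(W-m^2)+o(1)$. Then \eqref{dichotomy} and \eqref{log2} give $\kappa_-\,(1-m^2)\ge\kappa\,(1-m^2)$, which is impossible because $m<1$.

If $W<1/2$, the definition of $\kappa_d$ and \eqref{overlaps} give $D(u'')\ge\kappa_-\,(1-W-m^2)+o(1)$. Then \eqref{dichotomy} gives $0\ge W\,(\log2-\kappa_-)$, which is impossible because $W>0$.
\end{proof}

\section{Further results and concluding remarks}

Since $\delta$ and $\mathcal R$ are conformally invariant, Theorem~\ref{Thm:Main} has a Euclidean version without weights. Let $S_d=A\,|\S^d|^{2/d}$ be the optimal Sobolev constant. The formulas of Appendix~\ref{App:Stereo} give the following statement.

\begin{corollary}
Let $d\ge3$ and $U\in\dot{\mathrm H}^1(\R^d)$. Up to a universal factor, $\|\nabla U\|_{\mathrm L^2(\R^d)}^2-S_d\,\|U\|_{\mathrm L^q(\R^d)}^2$ is equal to the infimum of
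\[
\sum_k\int_{\R^d}\Big|\nabla\frac{U_k}{V_k}\Big|^2\,V_k^2\,dx+S_d\,\bigg(\sum_k\|U_k\|_{\mathrm L^q(\R^d)}^2-\Big(\sum_k\|U_k\|_{\mathrm L^q(\R^d)}^q\Big)^{2/q}\bigg)
\]
over all decompositions $U^2=\sum_kU_k^2$ with $0\le U_k\in\dot{\mathrm H}^1(\R^d)$ and all functions $V_k(x)=(\lambda_k^2+|x-x_k|^2)^{1-d/2}$ with $\lambda_k>0$, $x_k\in\R^d$.
\end{corollary}

Proposition~\ref{Prop:Compare} and \eqref{DEFFL} provide a quadratic stability estimate for the subcritical inequalities which does not degenerate at the critical exponent.

\begin{corollary}
For any $d\ge3$, $p\in(1,2^*]$ and $u\in\HS$, we have $\delta_p(u)\ge\dfrac{p-1}{C\,d}\,\dist(u,\mathcal M)^2$.
\end{corollary}

We end with the limitations of these results. The constants in Theorems~\ref{Thm:Main}, \ref{Thm:Sub} and~\ref{Thm:Gap} can be computed from the proofs and from the explicit constant in \eqref{DEFFL}, but they are very large. Inequality~\eqref{DEFFL} is an ingredient of our argument, and we do not give a new proof of it. Theorem~\ref{Thm:Limit} identifies two optimal constants with each other. It gives neither a rate of convergence nor the value of $\kappa\in(0,\log2]$. Finally, the splitting argument of Section~\ref{Sec:Split} uses little more than a localization formula. It would be interesting to know whether Theorem~\ref{Thm:Gap}, and with it Theorem~\ref{Thm:Main}, extends to the fractional Sobolev inequalities.

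\appendix
\section*{Appendices}
\section{The entropies as integrals}\label{App:Entropy}

For $t\ge0$ and $p\in(1,6]$, $p\ne2$, let
\[
h_p(t)=\frac{t^p-t^2}{p-2}\qquad\text{and}\qquad g_p(t)=h_p(t)+\frac{1-t^p}p\,.
\]
We have $g_p(0)=1/p$, $g_p(1)=0$, $g_p''(1)=2$ and
\begin{equation}\label{gprime}
g_p'(t)=2\,t\int_0^{\log t}e^{(p-2)\,y}\,dy\,.
\end{equation}
Thus $g_p$ decreases on $[0,1]$, increases on $[1,\infty)$ and is nonnegative. A direct computation shows that
\begin{equation}\label{eg}
\ent_p(u)=\iS{h_p(|u|)}-h_p(\|u\|_p)=\iS{g_p(|u|)}-g_p(\|u\|_p)\le\iS{g_p(|u|)}\,,
\end{equation}
with equality if $\|u\|_p=1$. For $2<q\le6$ and $T\ge1$, \eqref{gprime} gives $|g_q'(t)|\le2\,T^5\,|t-1|$ on $[0,T]$, hence $g_q(t)\le T^5\,(t-1)^2$ on this interval. For $t\ge1$ we have $g_q(t)\le h_q(t)\le t^q\log t$. The function $h_q$ is nonpositive on $[0,1]$, increasing on $[1,\infty)$, and satisfies $h_q(t)\ge t^2\log t$ and $h_q'(t)\le t^{q-1}\,(1+2\log_+t)$.

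\section{Conformal invariance and stereographic projection}\label{App:Stereo}

A conformal diffeomorphism $\Psi$ of $\S^d$ with Jacobian $J_\Psi$ acts by $u\mapsto J_\Psi^{1/q}\,u\circ\Psi$. This action preserves $\Q$ and $\|\cdot\|_q$, maps splittings to splittings and is transitive on the bubbles. Hence $\delta$, $\fis_\star$, $\mathcal R$, $\m$ and $\Lambda$ are invariant.

Let $\Sigma:\R^d\to\S^d$ be the inverse stereographic projection and let $U(x)=\big(\frac2{1+|x|^2}\big)^{(d-2)/2}\,u(\Sigma(x))$. Then
\[
\int_{\R^d}|U|^q\,dx=|\S^d|\,\|u\|_q^q\,,\qquad\int_{\R^d}|\nabla U|^2\,dx=|\S^d|\,\Q(u)\,,
\]
\[
\int_{\R^d}U^2\,|\nabla(f\circ\Sigma)|^2\,dx=|\S^d|\iS{u^2\,|\nabla f|^2}\,.
\]
The bubbles correspond to the functions $\big(2\lambda/(\lambda^2+|x-x_0|^2)\big)^{(d-2)/2}$, with center $x_0\in\R^d$ and scale $\lambda>0$. If $f\circ\Sigma$ is bounded and has a gradient in $\mathrm L^2(\R^d)$, then $f\in\HS$, because the conformal factor is bounded and a point has zero capacity.

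\end{document}
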